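\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\IC}{{\mathbb C}}
\newcommand{\ID}{{\mathbb D}}
\newcommand{\IH}{{\mathbb H}}
\newcommand{\II}{{\mathbb I}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\ko}{{\mathcal O}}
\newcommand{\ki}{{\mathcal I}}
\newcommand{\kp}{{\mathcal P}}
\newcommand{\kq}{{\mathcal Q}}
\newcommand{\gothg}{{\mathfrak g}}
\newcommand{\gothp}{{\mathfrak p}}
\newcommand{\gothq}{{\mathfrak q}}
\newcommand{\bfe}{{\mathbf e}}
\newcommand{\bfu}{{\mathbf u}}
\newcommand{\bfv}{{\mathbf v}}
\newcommand{\bfw}{{\mathbf w}}
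\newcommand{\tensor}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{{\rm pt}}
\newcommand{\vacuum}{\mathbf{1}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\title[Quantum Cup Product]{The quantum cup product of the Hilbert scheme for K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lehn and Sorger identified the cohomology ring of the Hilbert scheme $X^{[n]}$
of a K3 surface with an explicit algebra $H^{[n]}$. We deform the product of
$H^{[n]}$ by a residue formula and show that the result is the reduced quantum
cohomology ring of $X^{[n]}$, for all $n\geq2$ and all curve classes. For
multiplication by a divisor we evaluate the formula in terms of theta
functions. This proves a conjecture of Oberdieck.
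\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a projective K3 surface and $X^{[n]}$ its Hilbert scheme of $n$
points. From the Frobenius algebra $H=H^*(X)$ and the symmetric group, Lehn and
Sorger \cite{LS} build a ring $H^{[n]}$ and prove that it is isomorphic to
$H^*(X^{[n]})$. For a general surface the comparison with the symmetric product
has to be corrected by Gromov--Witten invariants \cite{LQ,Nes2}. For a K3
surface these vanish, because $X^{[n]}$ is holomorphic symplectic. Its rational
curves are counted by a reduced virtual class instead, and they deform the cup
product to first order:
$$a*b=a\cup b+\hbar\sum_{d\neq0}(a*_db)\,t^d,\qquad\hbar^2=0.$$

This reduced quantum product was introduced by Oberdieck \cite{Ob1}. He
determined it for $n=2$, and for every $n$ he conjectured a formula for the
multiplication by divisors in Nakajima's basis. The coefficients in this formula
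were made explicit by van Ittersum, Oberdieck and Pixton \cite{IOP}. Curve
classes lying over a $(-2)$-curve or over the fibres of an elliptic fibration
are treated in \cite{MOb} and \cite{OPi}. For general classes the structure
constants are known to be stable pairs invariants of $X\times\IP^1$
\cite{Nes1}, to obey a multiple cover formula \cite{Ob2}, and to be
coefficients of quasi-Jacobi forms \cite{Ob3}. To our knowledge no formula for
the product was available for $n\geq3$, and the conjecture was open.

We extend the theorem of Lehn and Sorger to the quantum product. Theorem
\ref{th:Main} expresses $a*_db$, for all $a$, $b$ and $d$, by double residues
computed in the classical rings $H^{[n]}\tensor H^{[h]}$. Theorem
\ref{th:Divisor} is the conjectured formula for divisors. The first theorem
rests on the results and the localisation technique of \cite{Nes1} and
\cite{Ob2}. To pass to the second we show that the homology groups of the
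Hilbert schemes are the root spaces of a Lie algebra graded by the Mukai
lattice. Quantum multiplication by a divisor is then given by Casimir
operators, as in the work of Maulik and Okounkov on quiver varieties \cite{MO}.
Their matrix coefficients turn out to be one-loop amplitudes of the bosonic
string.

That sheaves on a K3 surface should give rise to a Lie algebra of string states
is an idea of Harvey and Moore \cite{HM}; see also \cite{DH}. We realise it
inside a lattice vertex algebra, in the manner of Joyce \cite{Joyce,BLM}, and we
borrow the main tools from the early theory of strings \cite{DDF,GT,GGRT}.

Section \ref{sc:Model} is algebraic: it constructs the Lie algebra and computes
the relevant traces. Section \ref{sc:Hilb} states the two theorems, identifies
the root spaces and collects the geometric results that we quote. Section
\ref{sc:Proof} contains the proofs.

The theorem of \cite{LS} also covers abelian, Enriques and bielliptic surfaces,
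which we do not treat. Our evaluation by theta functions is limited to products
in which one factor is a divisor.

\section{The algebraic model}\label{sc:Model}

\subsection{}
All vector spaces are complex. Let $\Lambda=H^*(X;\IZ)$ and
$H=\Lambda\tensor\IC$. We write elements as triples $(r,\alpha,s)$ with
$\alpha\in H^2(X)$, and use the Euler form
$$\big((r,\alpha,s),(r',\alpha',s')\big)=rs'+r's-\alpha\cdot\alpha'.$$
A \emph{root} is a vector $u\in\Lambda$ with $(u,u)=2$. Put
$$p=(0,0,-1),\qquad v_n=(1,0,1-n)=v_0+np,$$
so that $(v_n,v_n)=2-2n$ and $(p,v_n)=-1$.

For $u\in H$ let $V_u=S^*(H\tensor t^{-1}\IC[t^{-1}])e^u$. On it act operators
$\alpha(j)$, $\alpha\in H$, with
$[\alpha(i),\alpha'(j)]=i\delta_{i,-j}(\alpha,\alpha')$ and
$\alpha(0)=(\alpha,u)$, and the usual Virasoro operators $L_m$ of central charge
$24$, with $[L_m,\alpha(j)]=-j\alpha(m+j)$. Put
$$T=L_{-1},\qquad \check V_u=V_u/TV_u.$$
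If $(k,u)\neq0$, then $\ker k(1)$ is a complement to $TV_u$, because
$[k(1),T]=(k,u)$. An isometry $g$ of $H$ induces maps $V_u\to V_{gu}$. For
$g=-1$ we denote them by $\theta$.

Choose a bimultiplicative $\eps:\Lambda\times\Lambda\to\{\pm1\}$ with
$\eps(u,u)=(-1)^{(u,u)/2}$ and $\eps(p,\cdot)=1$. Then
$V=\bigoplus_{u\in\Lambda}V_u$ is a vertex algebra \cite{Kac}, in which
$$Y(e^w,z)|_{V_u}=\eps(w,u)\,z^{(w,u)}e^w
\exp\Big(\sum_{j>0}\frac{w(-j)}{j}z^j\Big)
\exp\Big(-\sum_{j>0}\frac{w(j)}{j}z^{-j}\Big).$$
Write $Y(a,z)=\sum a_{(j)}z^{-j-1}$. The quotient $\check V=V/TV$ is a Lie
algebra with bracket $[a,b]=a_{(0)}b$, and $\theta$ is an automorphism. We
identify $\alpha\in H$ with $\alpha(-1)e^0\in\check V_0$.

For $\lambda\in H$ orthogonal to $u$ define operators on $V_u$ by
$$E_\lambda=\lambda(1),\qquad
F_\lambda=-\lambda(-1)+\sum_{j>0}\frac1j\big(\lambda(-j)L_{j-1}-L_{-j-1}\lambda(j)\big).$$
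The second is modelled on the light-cone Lorentz generator of \cite{GGRT}.

\begin{lemma}\label{lem:EF}---
These operators descend to $\check V_u$ and satisfy
$[E_\lambda,F_\lambda]=(\lambda,\lambda)(L_0-1)$. If $\lambda$ is orthogonal to
$u,w\in\Lambda$, they are derivations for the bracket
$\check V_u\tensor\check V_w\to\check V_{u+w}$.
\end{lemma}

\begin{proof}
The commutator and the claims about $E_\lambda$ follow from
$[\lambda(1),L_m]=\lambda(m+1)$ and
$[\lambda(1),a_{(0)}]=(\lambda(0)a)_{(1)}+(\lambda(1)a)_{(0)}$. The remaining
claims are linear in $\lambda$, and $\langle u,w\rangle^\perp$ is spanned by
isotropic vectors. So assume $(\lambda,\lambda)=0$.

Let $V'\subset V$ be the sum of the $V_u$ with $u\perp\lambda$. Adjoin a
variable $\phi$ and add $(\alpha,\lambda)\partial/\partial\phi$ to each
$\alpha(0)$. The field $\phi+\sum_{j\neq0}\lambda(-j)z^j/j$ is translation
covariant, commutes with itself and with the $Y(e^u,z)$, and is local with
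respect to the fields $\sum\alpha(j)z^{-j-1}$. Hence $V'[\phi]$ is a vertex
algebra containing $V'$, with $T\phi=\lambda(-1)e^0$. The zero mode $D$ of
$L_{-2}\phi$ is a derivation and commutes with $T$. Expanding the normally
ordered product gives $Db=F_\lambda b+T(\phi b)$ for $b\in V'$. Therefore
$F_\lambda Tb=T(F_\lambda+\lambda(-1))b$ and
$$F_\lambda(a_{(0)}b)-(F_\lambda a)_{(0)}b-a_{(0)}F_\lambda b
=T\big(a_{(0)}(\phi b)-\phi\,a_{(0)}b\big).$$
The element in brackets is killed by $\partial/\partial\phi$, so it lies in $V'$.
\end{proof}

\subsection{}
Let $\widetilde H=H\oplus\IC\eta_+\oplus\IC\eta_-$ be the orthogonal sum of $H$
and a hyperbolic plane with $(\eta_+,\eta_-)=-1$. Define skew endomorphisms of
$\widetilde H$ by
$$\begin{array}{llll}
E_\lambda:&\eta_+\mapsto\lambda,&\alpha\mapsto(\lambda,\alpha)\eta_-,&\eta_-\mapsto0,\\
F_\lambda:&\eta_-\mapsto-\lambda,&\alpha\mapsto-(\lambda,\alpha)\eta_+,&\eta_+\mapsto0.
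\end{array}$$
For isotropic $k\in\Lambda$ and $\xi\in\widetilde H$ orthogonal to $k$, define
$P(\xi,k)\in\check V_k$ linearly in $\xi$ by
$$P(\eta_-,k)=e^k,\qquad P(\alpha,k)=\alpha(-1)e^k,\qquad P(\eta_+,k)=L_{-2}e^k.$$
Note that $P(k,k)=0$.

\begin{lemma}\label{lem:P}---
For $\lambda\perp k$ the map $P(\cdot,k)$ commutes with $E_\lambda$ and
$F_\lambda$. If $k'$ is isotropic, $s$ is a root, and both are orthogonal to
$k$, then
\begin{align}
[P(\xi,k),P(\xi',k')]&=\eps(k,k')P(\xi'',k+k'),\label{eq:PP}\\
[P(\xi,k),e^s]&=\eps(k,s)(\xi,s)\,e^{s+k},\label{eq:Pe}
\end{align}
where $\xi''=(\xi,k')\xi'-(\xi',k)\xi+\big((\xi,\xi')-(\xi,k')(\xi',k)\big)k$.
\end{lemma}

\begin{proof}
In the first claim only $F_\lambda P(\eta_+,k)=0$ is not immediate. We have
$L_1L_{-2}e^k=3Te^k$ and, as the central charge is $24$, $L_2L_{-2}e^k=12e^k$.
Hence
$$F_\lambda L_{-2}e^k=[\lambda(-1),L_{-2}]e^k+\tfrac32\lambda(-2)Te^k+4\lambda(-3)e^k
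=\tfrac32T\big(\lambda(-2)e^k\big).$$
For $\xi,\xi'\in H$ the two formulae are instances of Wick's theorem. Choose a
non-degenerate subspace $H'\subset H$ of dimension $3$ orthogonal to $k,k',s$.
The $E_\lambda,F_\lambda$ with $\lambda\in H'$ kill $e^s$, and in
$\End\widetilde H$ they generate
$\mathfrak{so}(H'\oplus\IC\eta_+\oplus\IC\eta_-)$. By Lemma \ref{lem:EF}, the
tensors $\xi\tensor\xi'$ for which (\ref{eq:PP}) holds lie in a submodule on
which it holds. A general pair $(\xi,\xi')$ is moved into $H\times H$ by the
corresponding group. This proves (\ref{eq:PP}), and (\ref{eq:Pe}) follows in
the same way.
\end{proof}

\subsection{}
Let $u\in H$ be non-zero with $(u,u)\in2\IZ$, and choose $\lambda\perp u$ with
$(\lambda,\lambda)=-2$. Then $(F_\lambda,2L_0-2,E_\lambda)$ is an
$\mathfrak{sl}_2$-triple on $\check V_u$. Define
$$\gothg_u=\{a\in\check V_u\mid F_\lambda^Na=0\text{ for }N\gg0\}.$$
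As $E_\lambda$ is locally nilpotent, this is the sum of all finite dimensional
submodules. The following argument is a variant of the proof of the no-ghost
theorem \cite{DDF,GT}.

\begin{proposition}\label{pr:Fock}---
\begin{enumerate}
\item Let $k\in\Lambda$ be isotropic and $s$ a root with $(k,s)=-1$. Then
$\bigoplus_{j\in\IZ}\gothg_{s+jk}$ is an irreducible Fock space of rank $24$
with vacuum $e^s$ for the operators $\ad P(\xi,jk)$, $j\neq0$.
\item The space $\gothg_u$ does not depend on $\lambda$. If $k\neq0$ is
isotropic, $\gothg_k$ consists of the elements $P(\xi,k)$.
\item $[\gothg_u,\gothg_w]\subset\gothg_{u+w}$ whenever $u,w,u+w\in\Lambda$ are
non-zero.
\end{enumerate}
\end{proposition}

\begin{proof}
We first prove (1) for $\lambda\perp k,s$. By Lemmas \ref{lem:EF} and
\ref{lem:P} the operators preserve the direct sum and satisfy
\begin{equation}\label{eq:Heis}
[\ad P(\xi,-ik),\ad P(\xi',jk)]=i\delta_{ij}(\xi,\xi').
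\end{equation}
For $j<0$ all weights of $\check V_{s+jk}$ are positive, so $\gothg_{s+jk}=0$.
Thus it suffices to show the following: if $u\in s+\IZ k$ and
$a\in\check V_u$ is killed by all $\ad P(\xi,-jk)$ with $j>0$, then
$a\in\IC e^s$.

Represent $a$ in $\ker k(1)$ and write $H=\IC k\oplus\IC u\oplus H'$ with
$H'=\langle k,u\rangle^\perp$. For $i>0$ we have
$k(i)=-i\,\partial/\partial u(-i)$. Up to a sign and the shift of $e^u$, the
field of $e^{-jk}$ acts on $V_u$ as $\psi(z)^j$, where
$$\psi=\psi_+\exp\Big(\sum_{i>0}\frac{k(i)}iz^{-i}\Big),\qquad
\psi_+=z\exp\Big(-\sum_{i>0}\frac{k(-i)}iz^i\Big).$$
Since $\psi_+^j=z^j+O(z^{j+1})$, each of the next three systems of equations is
triangular.

For $\xi=\eta_-$ the vector $\Res\psi^ja$ lies in $\ker k(1)$, so it is zero.
Hence the part $a'$ of $a$ of top degree in the variables $u(-i)$ satisfies
$\sum_{i>j}\frac1i\Res(z^{-i}\psi_+^j)\,k(i)a'=0$ for all $j>0$. It follows
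that $k(i)a'=0$ for all $i>0$. So $a$ does not involve the $u(-i)$.

For $\xi=\alpha\in H'$ we now get
$\sum_{i\geq j}\Res(z^{-i-1}\psi_+^j)\,\alpha(i)a=0$. So
$a\in\IC[k(-1),k(-2),\ldots]e^u$.

For $\xi=\eta_+$ the result is $\Res\sum_{m\geq-1}z^{-m-2}\psi^jL_ma$. Here
$\psi^jTa=\psi_+^j(Ta-jz^{-1}a)$, while the $L_m$ with $m\geq0$ preserve
$\IC[k(-1),\ldots]e^u$. Therefore
$$\sum_{m\geq j-1}\Res(z^{-m-2}\psi_+^j)\,L_ma=\delta_{j1}a.$$
Hence $L_0a=a$ and $L_ma=0$ for $m>0$. If $m$ were the largest index such that
$k(-m)$ occurs in $a$, then $L_ma=-m\,\partial a/\partial k(-m)\neq0$. So
$a\in\IC e^u$, and $u=s$ unless $a=0$.

Now let $u$ be arbitrary and let $\lambda,\lambda'$ be two choices. Comparing
both with a third, we may assume $\lambda\perp\lambda'$. There is an isotropic
$k\in H$ orthogonal to both with $(k,u)=-1$, and by Witt's theorem an isometry
takes $(u,k)$ to some $(v_n,p)$. The description in (1) does not involve
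$\lambda$, so the two spaces agree. It also gives $\dim\gothg_k=24$ for
isotropic $k$, and the $P(\xi,k)$ span a space of this dimension by
(\ref{eq:PP}) with $k'=-k$. For (3) choose $\lambda\perp u,w$ and apply Lemma
\ref{lem:EF}.
\end{proof}

In particular $g\gothg_u=\gothg_{gu}$ for every isometry $g$, and $\gothg_u$ is
stable under $E_\lambda$ for every $\lambda\perp u$.

\begin{proposition}\label{pr:form}---
For $0\neq u\in\Lambda$, $a\in\gothg_u$ and $b\in\gothg_{-u}$ one has
$[a,b]=B(a,b)u$ with a scalar $B(a,b)=B(b,a)$. The identity
$B([a,b],c)=B(a,[b,c])$ holds for $a\in\gothg_u$, $b\in\gothg_w$,
$c\in\gothg_{-u-w}$ if $u$ and $w$ are linearly independent.
\end{proposition}

\begin{proof}
The bracket $\check V_u\tensor\check V_{-u}\to\check V_0$ is compatible with
isometries, so we may take $u=v_n$ and use induction on $n$. We have
$[e^{v_0},e^{-v_0}]=-v_0$. For $n>0$ the space $\gothg_u$ is spanned by elements
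$a=[P,a']$ with $P\in\gothg_{jp}$, $j>0$, and
$$[a,b]=[P,[a',b]]-[a',[P,b]].$$
The first term lies in $[\gothg_{jp},\gothg_{-jp}]=\IC p$, and the second lies
in $\IC v_{n-j}$. So $[\gothg_u,\gothg_{-u}]\subset\langle u,p\rangle$. The left
hand side is stable under the orthogonal group of $u^\perp$, hence contained in
$\IC u$. The symmetry of $B$ is the antisymmetry of the bracket. The last claim
is the Jacobi identity, which reads
$B([a,b],c)(u+w)=B([b,c],a)u+B([c,a],b)w$.
\end{proof}

\subsection{}\label{ss:Wick}
For $j\neq0$ and $\gamma=(r,\alpha,s)$ put
$$\iota_j\gamma=-jr\,\eta_+-\alpha+\frac sj\,\eta_-,\qquad
\gothq_j(\gamma)=\ad P(\iota_j\gamma,jp).$$
Then $(\iota_i\gamma,\iota_j\gamma')=\frac ijrs'+\frac jir's-\alpha\cdot\alpha'$.
Let $y=e^z$, $\Delta=q\prod_{j>0}(1-q^j)^{24}$ and
$$\Theta(z)=(y^{1/2}-y^{-1/2})\prod_{j>0}\frac{(1-yq^j)(1-y^{-1}q^j)}{(1-q^j)^2},
\qquad G=-\Theta^2\,\partial_z^2\log\Theta.$$
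With $f(x)=\Theta(x+z)/\Theta(x)$ define, for non-zero integers $i$ and $j$,
$$\varphi_i=\Res_xf(x)^i,\qquad
\varphi_{i,j}=\Res_x\Res_{x'}f(x)^if(x')^j\,\partial_x\partial_{x'}\log\Theta(x-x').$$
A residue is taken at $0$ if the exponent is positive and at $-z$ if it is
negative. The order of the residues is irrelevant, because $f^j\,df^i$ is exact
if $i$ and $j$ have the same sign. For instance,
$\varphi_{\pm1}=\pm\Theta$ and $\varphi_{1,-1}=-G$.

Consider two elements of $\gothg_{v_n}$,
\begin{equation}\label{eq:bc}
c=\prod_{i\leq\nu}\gothq_{n_i}(\gamma_i)\,e^{v_0},\qquad
b=\prod_{\nu<i\leq N}\gothq_{-n_i}(\gamma_i)\,e^{v_0},
\end{equation}
where $n_i>0$ for $i\leq\nu$ and $n_i<0$ for $i>\nu$. For $\beta\in H^2(X)$ put
$$W_\beta(b,c)=(-1)^{n+\nu}\sum_\pi\ \prod_{i<j=\pi(i)}
(\iota_{n_i}\gamma_i,\iota_{n_j}\gamma_j)\,\varphi_{n_i,n_j}
\prod_{i=\pi(i)}\varphi_{n_i}\int_X\gamma_i\beta,$$
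where $\pi$ runs through all permutations in $S_N$ with $\pi^2=1$. Coefficients
$[q^iy^m]$ are taken in the region $|q|<|y|<1$.

\begin{proposition}\label{pr:trace}---
Let $w=(0,\beta,m)\in\Lambda$, where $\beta$ is primitive and
$\beta\cdot\beta=2h-2$. Then
$$\Tr_{\gothg_w}(\ad c\circ\ad\theta b)
=(-1)^{n+1}[q^{h-1}y^m]\,\frac{W_\beta(b,c)}{\Theta^2\Delta}.$$
\end{proposition}

\begin{proof}
{\em Step 1}. Let $\widetilde V$ be the vertex algebra obtained from $V$ by
using oscillators for all of $\widetilde H$. Its central charge is $26$. Let
$\tilde\gothg_u$ be the relative semi-infinite cohomology of the Virasoro
algebra with coefficients in $\widetilde V_u$. It is computed by a finite
complex, namely the weight one part of the tensor product of $\widetilde V_u$
and an exterior algebra with two generators of each positive weight. This
complex is functorial for maps of Virasoro modules. For $u\neq0$ its cohomology
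is concentrated in degree zero \cite{FGZ}. So every endomorphism $\rho$ of the
Virasoro module $\widetilde V_u$ satisfies
\begin{equation}\label{eq:Lefschetz}
\Tr_{\tilde\gothg_u}\rho=[q^0]\ \prod_{j>0}(1-q^j)^2\cdot
\Tr_{\widetilde V_u}(\rho\,q^{L_0-1}).
\end{equation}
Taking $\rho=1$ gives $\dim\tilde\gothg_u=\dim\gothg_u$.

The vectors $\widetilde P(\xi,k)=\xi(-1)e^k$, and $e^s$ for roots $s$, are
primary of weight one. Their zero modes commute with the Virasoro algebra, so
they act on $\bigoplus\tilde\gothg_u$. By Wick's theorem they satisfy
(\ref{eq:PP}) and (\ref{eq:Pe}).

{\em Step 2}. Choose an isotropic $k\in H^2(X;\IZ)$ with $k\cdot\beta=1$. Let
$M$ and $\widetilde M$ be the sums of the $\gothg_u$ and of the
$\tilde\gothg_u$ over all $u\in\Lambda$ with $(k,u)=-1$. Each coset $u+\IZ k$
contains exactly one root $s$. By Proposition \ref{pr:Fock} and the equality of
dimensions, the corresponding summands of $M$ and $\widetilde M$ are irreducible
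Fock spaces with vacuum $e^s$. We use this to identify $M$ with $\widetilde M$.

Consider the elements $e^{\pm v_0+jk}$ and $P(\xi,ip+jk)$ with $i\neq0$. Each of
them acts on $M$ and on $\widetilde M$. We claim that the two actions agree. The
span of the differences is stable under commutators with the operators in
(\ref{eq:Heis}), by (\ref{eq:PP}) and (\ref{eq:Pe}). Moving creation operators
to the left and annihilation operators to the right, we are reduced to matrix
coefficients between vacua $e^s$ and $e^{s'}$. For the elements $P$ these are
given on both sides by (\ref{eq:Pe}). For $e^{s'-s}$ they equal $\eps(s'-s,s)$
on both sides. This proves the claim.

Since $\theta P(\iota_j\gamma,jp)=-P(\iota_{-j}\gamma,-jp)$, the operators
$\ad c$ and $\ad\theta b$ on $M$ are therefore the zero modes of the primary
vectors
$$\tilde c=\prod_{i\leq\nu}\widetilde P(\xi_i,n_ip)_{(0)}e^{v_0},\qquad
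\tilde b=(-1)^{N-\nu}\prod_{i>\nu}\widetilde P(\xi_i,n_ip)_{(0)}e^{-v_0},$$
where $\xi_i=\iota_{n_i}\gamma_i$.

{\em Step 3}. For $a$ of weight one put $a[\sigma]=e^\sigma Y(a,e^\sigma)$. By
(\ref{eq:Lefschetz}) the trace we want is the coefficient of $q^0y^0$ in
$\prod_j(1-q^j)^2\Tr_{\widetilde V_w}(\tilde c[0]\,\tilde b[z]\,q^{L_0-1})$. By
the associativity of vertex operators, this function is obtained from
\begin{equation}\label{eq:corr}
\prod_{j>0}(1-q^j)^2\cdot\Tr_{\widetilde V_w}\Big(\prod_i\widetilde P(\xi_i,n_ip)[\sigma_i]\cdot
e^{v_0}[0]\,e^{-v_0}[z]\,q^{L_0-1}\Big)
\end{equation}
by taking iterated residues, at $\sigma_i=0$ for $i\leq\nu$ and at $\sigma_i=z$
for $i>\nu$. The $\xi_i$ are orthogonal to $v_0$ and $p$, so currents and
exponentials decouple. Moreover $(v_0,w)=m$ and $(p,w)=0$, and the cocycle
contributes $\eps(v_0,v_0)=-1$. The formula for the correlation functions of
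free bosons on a torus (see \cite{MT}) now shows that (\ref{eq:corr}) equals
$$-\frac{q^{1-h}y^{-m}}{\Theta(z)^2\Delta}\prod_if(-\sigma_i)^{n_i}
\sum_\pi\prod_{i<j=\pi(i)}\!(\xi_i,\xi_j)\,
\partial_{\sigma_i}\partial_{\sigma_j}\log\Theta(\sigma_i-\sigma_j)
\prod_{i=\pi(i)}\!(\xi_i,w).$$
Here $(\xi_i,w)=\int_X\gamma_i\beta$. The substitution $\sigma_i=-x_i$
multiplies the residues by $(-1)^N$, and the assertion follows.
\end{proof}

\subsection{}
Let $R$ be a graded commutative algebra with $R^0=\IC$. In the applications
$R^j$ is the cohomology of a variety in degree $2j$. A \emph{family} of class
$u$ is a formal sum $\bfu=u+\bfu_1+\bfu_2+\cdots$ with $\bfu_j\in R^j\tensor H$.
For two families put
\begin{align*}
\Omega(\bfu)&=\exp\Big(\sum_{j>0}(j-1)!\,\bfu_j(-j)\Big)e^u,\\
\bfe(\bfu,\bfw;z)&=\exp\Big(\sum_{i,j\geq0}(-1)^i(\bfu_i,\bfw_j)\,\partial_z^{i+j}\log z\Big).
\end{align*}
For $u,w\in\Lambda$ the latter is a Laurent series in $z^{-1}$. From now on
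$\Res_z$ denotes the coefficient of $z^{-1}$. We have
\begin{equation}\label{eq:Joyce}
\begin{gathered}
\Omega(e^z\bfu)=e^{zT}\Omega(\bfu),\\
Y(\Omega(\bfw),z)\,\Omega(\bfu)=\eps(w,u)\,\bfe(\bfu,\bfw;z)\,\Omega(\bfu+e^z\bfw).
\end{gathered}
\end{equation}
The first identity follows by differentiation. The second is Joyce's formula
\cite{Joyce}. To check it, note that $Y(\Omega(\bfw),z)$ is, up to the cocycle
and the shift $e^w$, the normally ordered exponential of
$$\sum_{j\geq0}\partial_z^j\Big(\bfw_j(0)\log z+\sum_{i\neq0}\bfw_j(-i)\frac{z^i}i\Big),$$
and that $\alpha(i)\Omega(\bfu)=i!\,(\alpha,\bfu_i)\Omega(\bfu)$ for $i\geq0$.

Let $\ID_u$ be the graded dual of $\check V_u$, and write
$a(\bfu)=\langle a,\Omega(\bfu)\rangle$ for $a\in\ID_u$. This identifies $\ID_u$
with the ring of all polynomial functions of $\bfu_1,\bfu_2,\ldots$ that satisfy
$a(e^z\bfu)=a(\bfu)$.

\section{Hilbert schemes}\label{sc:Hilb}

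\subsection{}
We identify $\IH_n=H^*(X^{[n]};\IC)$ with the ring $H^{[n]}$ of \cite{LS},
without shifting degrees. The Mukai vector of the universal ideal sheaf,
$$\bfv^{[n]}={\rm ch}(\ki)\sqrt{{\rm td}(X)}\ \in H^{[n]}\tensor H,$$
is a family of class $v_n$. Its components are written out in Nakajima's basis
in \cite[Corollary 4.8]{LQW2}. By Proposition \ref{pr:Omega} below, the ring
homomorphism $\ID_{v_n}\to H^{[n]}$, $a\mapsto a(\bfv^{[n]})$, is surjective. We
use the same letter for $a$ and for its image.

Let $w\in\Lambda$ with $(w,w)=2-2h$ and $w\neq0$. If $h\geq0$, choose an
isometry $g$ of $H$ with $gv_h=w$, and put $\bfv=\bfv^{[n]}$ and
$\bfw=g\bfv^{[h]}$. For $a,b\in\ID_{v_n}$ define
\begin{gather*}
\nabla a=a\big(\bfv+e^x(e^z-1)\bfw\big)-a(\bfv)\ \in(H^{[n]}\tensor H^{[h]})[x,z],\\
\Phi_w(a,b)=\int_{X^{[h]}}\Res_x\Res_z\,
\frac{\bfe(\bfv-e^x\bfw,\,e^x\bfw;\,z)}{z\cdot\bfe(\bfv,\bfw;x)}\,
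\nabla a\,\nabla b\ \in H^{[n]}.
\end{gather*}
We shall see in \ref{ss:indep} that this does not depend on $g$. If $h<0$, put
$\Phi_w=0$.

Let $n\geq2$. For $\alpha\in H^2(X)$ let $D_\alpha=(\alpha,\bfv_1)$ be the
associated divisor class, which comes from the symmetric product. A class
$d\in H_2(X^{[n]};\IZ)$ is written as a pair $(\beta,m)$ with
$\beta\in H^2(X;\IZ)$, where
$$D_\alpha\cdot d=\alpha\cdot\beta,\qquad c_1(\ko^{[n]})\cdot d=m.$$
If $d\neq0$ is effective, then either $\beta$ is non-zero and effective, or
$\beta=0$ and $m>0$. We put $w(d)=(0,\beta,m)$ in the first case and
$w(d)=v_{n-m}$ in the second. The reduced Gromov--Witten invariants of genus
zero are denoted by $\langle\cdots\rangle_d$, and the quantum product is defined
by $\int(a*_db)\,c=\langle a,b,c\rangle_d$, see \cite{Ob1}. Our main results are
the following.

\begin{theorem}\label{th:Main}---
Let $X$ be a projective K3 surface and $n\geq2$. The reduced quantum cohomology
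ring of $X^{[n]}$ is the first order deformation of $H^{[n]}$ given by
$$a*_db=(-1)^m\sum_{\ell\mid d}\Phi_{w(d/\ell)}(a,b)$$
for all $a,b\in\ID_{v_n}$ and all $d=(\beta,m)$ of the two kinds above.
\end{theorem}

\begin{theorem}\label{th:Divisor}---
Let $\beta\neq0$ be effective and $d=(\beta,m)$. Let $b,c\in\IH_n$ be the
classes obtained from (\ref{eq:bc}) by reading $\gothq_j$ as Nakajima's creation
operator and $e^{v_0}$ as the vacuum. Then
$$\langle b,c\rangle_d=(-1)^{m+1}\sum_{\ell\mid d}\frac1\ell\,
\big[q^{\beta\cdot\beta/2\ell^2}y^{m/\ell}\big]\,
\frac{W_{\beta/\ell}(b,c)-G^n\int_{X^{[n]}}bc}{\Theta^2\Delta}.$$
\end{theorem}

By the divisor equation, $\int(D*_db)\,c=(D\cdot d)\langle b,c\rangle_d$ for
every divisor class $D$.

\subsection{}
We use the following facts in the conventions of \cite[\S3]{LS}. The space
$\IH=\bigoplus\IH_n$ is an irreducible Fock space with vacuum $\vacuum$ and
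creation operators $\gothp_{-j}(\gamma)$, $j>0$. Their adjoints
$\gothp_j(\gamma)$ with respect to the forms $(-1)^n\int_{X^{[n]}}ab$ satisfy
$[\gothp_i(\gamma),\gothp_{-j}(\gamma')]=-i\delta_{ij}\int_X\gamma\gamma'$. If
$\partial$ denotes multiplication by $c_1(\ko^{[n]})$, then by \cite{Lehn}
\begin{equation}\label{eq:Lehn}
\begin{gathered}
{}[[\partial,\gothp_{-1}(\gamma)],\gothp_{-j}(\gamma')]=-j\,\gothp_{-j-1}(\gamma\gamma'),\\
{}[D_\alpha,\gothp_{-j}(\gamma)]=j\,\gothp_{-j}(\alpha\gamma).
\end{gathered}
\end{equation}
In particular $\partial$ and the $\gothp_{-1}(\gamma)$ generate $\IH$ from
$\vacuum$. Finally, the K\"unneth components of $\bfv^{[n]}$ generate the ring
$\IH_n$ \cite{LQW1}.

Suppose that $\bfu$ and $\bfw$ are the Mukai vectors of families $\mathcal U$
and $\mathcal W$ of complexes on $X$. By Riemann--Roch, $\bfe(\bfu,\bfw;z)$ is
the equivariant Euler class of $R\Hom(\mathcal U,\mathcal W)$, placed in weight
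$z$. If this complex is represented by a map of vector bundles $R^0\to R^1$, the
scheme $\IP$ of lines in $\Hom(\mathcal U,\mathcal W)$ is the zero locus of a
section of $R^1(1)$ on the bundle of lines in $R^0$. This gives it a virtual
class, and with $x=c_1(\ko(1))$ the push-forward to the base is
\begin{equation}\label{eq:push}
x^j\cap[\IP]^{\rm vir}\longmapsto\Res_x\frac{x^j}{\bfe(\bfu,\bfw;x)}.
\end{equation}

\begin{proposition}\label{pr:Omega}---
The map $\Gamma(c)=\int_{X^{[n]}}c\cdot\Omega(\bfv^{[n]})$ is an isomorphism
$\IH_n\to\gothg_{v_n}$. It transforms $\gothp_{-j}(\gamma)$ into
$\gothq_j(\gamma)$ for all $j\neq0$, and
\begin{equation}\label{eq:pairing}
\int_{X^{[n]}}bc=(-1)^{n+1}B(\Gamma c,\theta\Gamma b).
\end{equation}
\end{proposition}

\begin{proof}
As a map to $V_{v_n}$, $\Gamma$ is injective by the theorem on generators. Its
image lies in $\ker p(1)$, since $c_1(\ki)=0$. So $\Gamma$ is also injective as
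a map to $\check V_{v_n}$.

The nested Hilbert scheme $X^{[n,n+1]}$ is the scheme of lines in
$\Hom(\ki,\ko_\Delta)$ over $X^{[n]}\times X$, where $\ko_\Delta$ is the
structure sheaf of the diagonal. It is smooth of the expected dimension. By
(\ref{eq:push}) and (\ref{eq:Joyce}), $\gothp_{-1}(\gamma)$ therefore becomes
the zero mode of $\int_X\gamma\cdot\Omega(-v(\ko_\Delta))$. With bases
$\alpha_i,\alpha^i$ of $H^2(X)$ that are dual for the intersection form,
$$v(\ko_\Delta)=1\tensor\pt+\sum\alpha^i\tensor\alpha_i+\pt\tensor(1-\pt).$$
Put $o=(1,0,0)$. For $\gamma=\pt,\alpha,1$ we obtain the vectors $e^p$,
$-\alpha(-1)e^p$ and
$$\Big(\tfrac12\sum\alpha^i(-1)\alpha_i(-1)-o(-2)-p(-2)\Big)e^p
=-L_{-2}e^p-T\big(o(-1)e^p\big).$$
So $\gothp_{-1}(\gamma)$ becomes $\gothq_1(\gamma)$. Next, $D_\alpha$ becomes
$E_\alpha$, and $\partial$ becomes $-v_0(1)$. On $\ker p(1)$ the latter equals
$-E_\delta$, where $\delta=v_0+(2-n)p$ is orthogonal to $v_n$. Hence
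$\Gamma(\IH_n)\subset\gothg_{v_n}$, and both spaces have the same dimension.

Assume that $\gothp_{-j}$ becomes $\gothq_j$ for some $j>0$. Let
$a=\alpha(-1)e^p$ and $a'=\alpha'(-1)e^{jp}$. Their zero modes preserve
$\ker p(1)$. We have $[-v_0(1),a_{(0)}]=a_{(1)}$ and
$$[a_{(1)},a'_{(0)}]=(a_{(0)}a')_{(1)}+(a_{(1)}a')_{(0)}
=\frac j{j+1}(\alpha,\alpha')\,(e^{(j+1)p})_{(0)}.$$
Comparison with (\ref{eq:Lehn}) shows that the difference
$\rho(\gamma)=\Gamma\gothp_{-j-1}(\gamma)\Gamma^{-1}-\gothq_{j+1}(\gamma)$
vanishes for $\gamma=\pt$. By (\ref{eq:Lehn}) and Lemma \ref{lem:P},
$[E_\alpha,\rho(\gamma)]=(j+1)\rho(\alpha\gamma)$. Take $\alpha\cdot\alpha=2$.
Then $\rho(1)$ is a vector of weight $2$ in the finite dimensional
$\mathfrak{sl}_2$-module $\Hom(\gothg_{v_n},\gothg_{v_{n+j+1}})$, and it is
killed by the square of the lowering operator. So $\rho(1)=0$, and hence
$\rho=0$.

By (\ref{eq:Heis}), $\gothq_{-j}(\gamma)$ and $\gothp_j(\gamma)$ have the same
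commutators with all creation operators, so they correspond as well. By
Proposition \ref{pr:form}, $\gothq_{-j}(\gamma)$ is adjoint to
$\gothq_j(\gamma)$ for the form $B(\cdot,\theta\,\cdot)$. As
$B(e^{v_0},e^{-v_0})=-1$, this implies (\ref{eq:pairing}).
\end{proof}

\subsection{}\label{ss:indep}
By (\ref{eq:pairing}), the element $\Gamma(1)\in\gothg_{v_n}$ is characterised
by the property that $(-1)^{n+1}B(\Gamma(1),\theta b)$ is the coefficient of
$e^{v_n}$ in $b$. So it is fixed by all isometries that fix $v_n$.

For $c\in\ID_{v_n}$, the product of $c(\bfv)$ and the double residue in the
definition of $\Phi_w$ is an element of $\ID_{v_n}\tensor\ID_w$. Indeed, a twist
of $\bfv$ or $\bfw$ is absorbed by a translation of $x$. The number
$\int c\,\Phi_w(a,b)$ is the value of this element on
$\Gamma(1)\tensor g\Gamma(1)$. Hence it is independent of $g$, and it does not
change if an isometry fixing $v_n$ is applied to $a,b,c$ and $w$.

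We need three further results from the literature. For the first, let
$w=(0,\beta,m)$ with $\beta$ effective, and assume that all curves in $|\beta|$
are integral. The moduli space $M(w)$ of pure sheaves of class $w$ is then
smooth and projective of dimension $2h$. It carries a twisted universal sheaf
$\kq$, whose Mukai vector is defined up to a factor $e^\lambda$ with
$\lambda\in H^2(M(w))$.

\begin{theorem}\label{th:Markman}---
There is an isometry $g$ with $gv_h=w$ such that
$\int_{M(w)}a(v(\kq))=\int_{X^{[h]}}a(g\bfv^{[h]})$ for all $a\in\ID_w$.
\end{theorem}

For $h\geq2$ this is due to Markman \cite{Mar}; see also \cite{Ob4}. For $h=1$
it follows from Mukai's theorem \cite{Muk} that the universal sheaf induces an
isometry of Mukai lattices. For $h=0$ it is trivial.

\subsection{}\label{ss:pairs}
Consider stable pairs on $X\times\IP^1$ of class $\beta+n[\IP^1]$ and Euler
characteristic $n+m$, relative to some fibres. We say that they have degree
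$d=(\beta,m)$. For $d=0$ the moduli space is $X^{[n]}$. For $d\neq0$ the
obstruction sheaf has a trivial quotient of rank one, and removing it defines a
reduced class of dimension $2n+1$. The reduced classes satisfy the degeneration
and localisation formulae. In these formulae every term whose obstruction sheaf
has a trivial quotient of rank two is zero. This applies in particular when two
components of the target carry a non-zero degree. For these facts see
\cite{MPT,Nes1,Ob2}.

\begin{theorem}[Nesterov \cite{Nes1}]\label{th:Nesterov}---
For $d\neq0$, the reduced stable pairs invariant of degree $d$ relative to three
fibres, with relative conditions $a,b,c\in\IH_n$, equals
$\langle a,b,c\rangle_d$.
\end{theorem}

\begin{theorem}[Oberdieck \cite{Ob2}]\label{th:MC}---
Let $\beta\neq0$ be effective. For each $\ell\mid d$ let $g_\ell$ be a real
isometry from $H^2(X)$ to the second cohomology of a K3 surface that takes
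$\beta/\ell$ to a primitive effective class. Let it act on $\IH_n$ through
Nakajima's basis. Then
$$\langle a,b,c\rangle_d=\sum_{\ell\mid d}(-1)^{m+m/\ell}
\langle g_\ell a,g_\ell b,g_\ell c\rangle_{(g_\ell(\beta/\ell),\,m/\ell)}.$$
\end{theorem}

\section{Proof of Theorems \ref{th:Main} and \ref{th:Divisor}}\label{sc:Proof}

\subsection{}
By Proposition \ref{pr:Omega}, the action of $g_\ell$ in Theorem \ref{th:MC} is
its natural action on $\gothg_{v_n}$. In view of \ref{ss:indep} and the divisor
equation, we may therefore assume in both theorems that $\beta$ is zero or
primitive. If $\beta$ is primitive, we deform $(X,\beta)$. If
$\beta\cdot\beta<-2$, the class ceases to be effective and both sides of both
formulae vanish. Otherwise we may assume that all curves in $|\beta|$ are
integral.

Let $\kp_d$ be the moduli space of stable pairs of degree $d$ relative to
$X\times\{\infty\}$, with evaluation map ${\rm ev}:\kp_d\to X^{[n]}$. Let $\II$
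be the universal complex and $\II_0$ its derived restriction to $X\times\{0\}$.
For $a\in\ID_{v_n}$ put
$$\widehat a={\rm ev}_*\big(a(v(\II_0))\cap[\kp_d]^{\rm red}\big)\in\IH_n.$$
The operation lowers the complex degree by one, so $\widehat1=0$.

The class $a(v(\II_0))$ does not change if $0$ is replaced by another point of
$\IP^1\setminus\{\infty\}$. To compute $\widehat{ab}$ we may thus insert $a$ and
$b$ at different points and let a line bubble off at each of them. By
\ref{ss:pairs} the whole degree sits on one of the three components. The middle
component is governed by Theorem \ref{th:Nesterov}. Hence
\begin{equation}\label{eq:degen}
a*_db=\widehat{ab}-\widehat a\,b-a\,\widehat b+ab\,\widehat1.
\end{equation}

\subsection{}
We compute $\widehat a$ by localisation for the action of $\IC^*$ on $\IP^1$.
Let $t$ be the character of the coordinate at $0$, and $z=c_1(t)$. Then
$\widehat a$ is the coefficient of $z^0$ in the sum of the local contributions.
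If the target is expanded at $\infty$, the whole degree has to lie in the
expansion. In this case $a(v(\II_0))$ does not depend on $z$, and the node
contributes $1/(\pm z-\psi)$, where $\psi$ is the cotangent class. So only
negative powers of $z$ occur, and we may discard these terms.

The other fixed pairs are graded $\ko_X[t]$-modules $\bigoplus\mathcal G_jt^j$
with a section of degree zero. Here $\mathcal G_j=0$ for $j\ll0$, and
$\mathcal G_j=\ko_Z$ with $Z\in X^{[n]}$ for $j\gg0$. The weight spaces of the
associated complex are $I_j=[\ko_X\to\mathcal G_j]$ for $j\geq0$ and
$I_j=\mathcal G_j[-1]$ for $j<0$. They belong to the abelian category of
complexes in degrees $0,1$ whose $H^0$ has no zero dimensional subsheaf and
whose $H^1$ is zero dimensional. By stability the cones of the maps
$t:I_j\to I_{j+1}$ belong to it as well. So the distinct non-zero $I_j$ form a
flag
$$K_1\subsetneq\cdots\subsetneq K_{s+1}=I_Z,\qquad s\geq1.$$

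As in \cite{Ob2}, only $s=1$ contributes. We recall the reason. The dual of the
fixed part of $\Ext^2(\II,\II)$ contains the cokernel of
$$\bigoplus_i\Hom(K_{i+1},K_i)\longrightarrow\bigoplus_i\End(K_i),\qquad
(\rho_i)\mapsto(\rho_i\kappa_i-\kappa_{i-1}\rho_{i-1}),$$
where $\kappa_i:K_i\to K_{i+1}$ is the inclusion. Suppose that the image of
$(\rho_i)$ consists of scalars. Since $\kappa_s$ is injective and not
surjective, $\rho_s=0$. By descending induction all $\rho_i$ vanish. So the
$s+1$ identity maps are independent in the cokernel. After removing the trace we
are left with a trivial quotient of rank $s$ of the obstruction sheaf.

\subsection{}
Let $s=1$, $K=K_1$ and $Q=I_Z/K$, and let $\ell$ be the number of indices $j$
with $I_j=K$. There are two cases.

\noindent{\em Case 1}: $K$ has rank one. Then $Q$ is the kernel of
$\mathcal G_0\to\ko_Z$, a pure sheaf of dimension one. So $\beta\neq0$,
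$\ell=1$ and $Q\in M(w)$ with $w=(0,\beta,m)$. The sheaf $\mathcal G_0$ is the
push-out of $I_Z\to\ko_X$ along a non-zero map $I_Z\to Q$. Every such map
occurs, because the support of $Q$ is integral.

\noindent{\em Case 2}: $K$ has rank zero. Then $\beta=0$, and $K[1]$ is a
subsheaf of $\ko_Z$ of length $m/\ell$. So $Q=I_{Z'}$ for a subscheme
$Z'\subset Z$. We put $w=v_{n-m/\ell}$ and $M(w)=X^{[n-m/\ell]}$.

In both cases $w=w(d/\ell)$. The descriptions hold in families and identify the
fixed component with the scheme $\IP$ of lines in $\Hom(I_Z,Q)$ over
$X^{[n]}\times M(w)$. Moreover $\Ext^2(I_Z,Q)=\Hom(Q,I_Z)^*=0$, so
(\ref{eq:push}) applies. By Theorem \ref{th:Markman} we may compute as if the
Mukai vectors of $Q$ and $K$ on $\IP$ were $e^x\bfw$ and $\bfv-e^x\bfw$.

In $K$-theory $\II_0=K+t^\ell Q$, up to a power of $t$ that does not affect
$a$. Write $\chi$ for the class of $R\Hom$ on $X$. The virtual tangent bundle of
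$\kp_d$, restricted to $\IP$, is
\begin{multline*}
T_{X^{[n]}}-\frac{\chi(\II_0,\II_0)-\chi(I_Z,I_Z)}{1-t}\\
=T_{X^{[n]}}+\sum_{j=0}^{\ell-1}t^j\chi(K,Q)-\sum_{j=1}^{\ell}t^{-j}\chi(Q,K).
\end{multline*}
As $\chi(Q,Q)=2-T_{M(w)}$, its fixed part becomes
$T_{X^{[n]}}+T_{M(w)}+\chi(I_Z,Q)-1$ after reduction. This is the virtual
tangent bundle of $\IP$. A virtual class depends only on the scheme and on the
$K$-theory class of the virtual tangent bundle \cite{Sie}. So the reduced class
of the component is $[\IP]^{\rm vir}$.

In the moving part, $t^j\chi(K,Q)$ and $t^{-j}\chi(Q,K)$ are dual to each other,
and their rank is congruent to $m/\ell$ modulo $2$. The inverse Euler class of
the virtual normal bundle is therefore
$(-1)^m\bfe(\bfv-e^x\bfw,e^x\bfw;\ell z)$. Replacing $\ell z$ by $z$ does not
change the coefficient of $z^0$, so
$$\widehat a=(-1)^m\sum_{\ell\mid d}\int_{X^{[h]}}\Res_x\Res_z
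\frac{\bfe(\bfv-e^x\bfw,e^x\bfw;z)}{z\cdot\bfe(\bfv,\bfw;x)}\,
a\big(\bfv+e^x(e^z-1)\bfw\big),$$
where $h$ and $\bfw$ belong to $w(d/\ell)$. Substituting this into
(\ref{eq:degen}) proves Theorem \ref{th:Main}.\qed

\subsection{}
We turn to Theorem \ref{th:Divisor}. Let $\beta$ be primitive, $w=(0,\beta,m)$
and $v=v_n$. We identify $\IH_n$ with $\gothg_v$ by means of $\Gamma$, and we
choose a lift of $b$ to $\ID_v$. Since
$\nabla D_\alpha=-z\,\alpha\cdot\beta$, Theorem \ref{th:Main} and the divisor
equation give
$$\langle b,c\rangle_d=(-1)^{m+1}\int_{X^{[n]}\times X^{[h]}}c\cdot\Res_x\Res_z
\frac{\bfe(\bfv-e^x\bfw,e^x\bfw;z)}{\bfe(\bfv,\bfw;x)}\,\nabla b.$$
Without the factor $\nabla b$, the double residue has complex degree
$2-(w,w)=2h$. So the summand $-b(\bfv)$ of $\nabla b$ contributes
$-\mu\int bc$ to the integral, with a constant $\mu$ independent of $b$ and $c$.

To the other summand we apply (\ref{eq:Joyce}) twice. Using
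$\bfe(\bfv,\bfw;x)^{-1}=\bfe(\bfv,-\bfw;x)$ and
$\Omega(e^x\bfw)_{(0)}=\Omega(\bfw)_{(0)}$, we find
\begin{multline*}
\Res_x\Res_z\frac{\bfe(\bfv-e^x\bfw,e^x\bfw;z)}{\bfe(\bfv,\bfw;x)}\,
\Omega\big(\bfv+e^x(e^z-1)\bfw\big)\\
=\eps(w,v-w)\,\eps(-w,v)\,\Omega(\bfw)_{(0)}\Omega(-\bfw)_{(0)}\Omega(\bfv).
\end{multline*}
The sign equals $\eps(w,w)=(-1)^{h+1}$. By Proposition \ref{pr:Omega} and the
K\"unneth formula for the diagonal of $X^{[h]}$,
$$(-1)^{h+1}\int_{X^{[h]}}\Omega(\bfw)\tensor\Omega(-\bfw)=\sum_ia_i\tensor a^i,$$
where $a_i\in\gothg_w$ and $a^i\in\gothg_{-w}$ are dual bases for $B$. Hence
$$\langle b,c\rangle_d=(-1)^{m+1}\int_{X^{[n]}}b\cdot(C_w-\mu)c,\qquad
C_w=\sum_i\ad a_i\circ\ad a^i.$$
By Proposition \ref{pr:form},
$$B(C_wc,\theta b)=\sum_iB\big(a^i,[c,[\theta b,a_i]]\big)
=\Tr_{\gothg_w}(\ad c\circ\ad\theta b).$$
Together with (\ref{eq:pairing}) and Proposition \ref{pr:trace} this yields
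$$\int_{X^{[n]}}b\cdot C_wc=[q^{h-1}y^m]\,\frac{W_\beta(b,c)}{\Theta^2\Delta}.$$
To find $\mu$, take the unit $b=\gothp_{-1}(1)^n\vacuum/n!$ and the point class
$c=\gothp_{-1}(\pt)^n\vacuum$. Then $\langle b,c\rangle_d=0$ and
$W_\beta(b,c)=(-\varphi_{1,-1})^n=G^n$. So
$\mu=[q^{h-1}y^m]\,G^n/\Theta^2\Delta$, and Theorem \ref{th:Divisor}
follows.\qed

\begin{example}---
Let $\alpha\cdot\alpha=0$ and $\alpha\cdot\beta=1$. For
$b=c=\gothp_{-1}(\alpha)^n\vacuum$ only $\pi=1$ contributes, and
$$\langle b,b\rangle_d=(-1)^m[q^{h-1}y^m]\,(-\Theta^2)^{n-1}/\Delta.$$
For $b=D_\alpha$ and $c=\gothp_{-1}(\alpha)\gothp_{-1}(\pt)^{n-1}\vacuum$ one
obtains $(-1)^m[q^{h-1}y^m]\,G^{n-1}/\Delta$. Both values agree with those
found geometrically in \cite{Ob1}.
\end{example}

\begin{remark}---
The residues $\varphi_i$ appear in \cite{IOP}, whereas the functions with two
indices are introduced there by a differential equation in $q$. For comparison,
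put $\zeta=\partial\log\Theta$, $u=\partial\log f$ and $D=q\,\partial_q$. The
addition formula for the Weierstrass function and the heat equation give
$$\zeta(x-x')\big(u(x)-u(x')\big)=D\log\big(f(x)f(x')\big)
-u(x)\zeta(x'+z)-\zeta(x)u(x').$$
Multiplying by $f(x)^if(x')^j$ and integrating by parts, we recover the relation
$(i+j)\varphi_{i,j}=i\,\varphi_iD\varphi_j+j\,\varphi_jD\varphi_i$ of
\cite{IOP}. Our $\varphi_{i,-i}$ is normalised to have constant term $-|i|$ in
$q$ instead of $0$.
\end{remark}

\end{document}
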